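\documentclass[a4paper]{article}

\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}[conjecture]{Problem}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Nearly perfect matchings and edge colourings\\
in $r$-graphs with small pair degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a $D$-regular linear $4$-graph on $n$ vertices. We prove that $H$
has a matching missing at most $nD^{-1+o(1)}$ vertices. The exponent is best
possible. More generally, a fractional matching in an $r$-graph in which every
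pair of vertices has weight at most $\alpha$ can be rounded with relative loss
$\alpha^{\min\{1,2/(r-2)\}-o(1)}$. We deduce that every Latin square of order
$n$ can be partitioned into $n+n^{o(1)}$ partial transversals, and that the
chromatic index of a Steiner system $S(2,3,n)$ or $S(2,4,n)$ exceeds its degree
by at most $n^{o(1)}$.
\end{abstract}

\section{Introduction}

A regular bipartite graph has a perfect matching, and even a partition of its
edges into perfect matchings. Both statements fail in hypergraphs, and one would
like to know by how much. For Latin squares, the Brualdi--Ryser conjecture says
that the first one hardly fails at all. Aharoni, Georgakopoulos and Spr\"ussel
\cite{AGS}, following Stein, conjectured that far weaker regularity assumptions
have the same effect. In its exact form this is false \cite{PS}. In this paper
we estimate the loss when all that is known is that pairs of vertices have small
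degree, and for edges of size at most $4$ we determine its exponent.

An {\em $r$-graph} $H=(V,E)$ is an $r$-uniform hypergraph. It is {\em linear} if
any two vertices lie in at most one edge. We write $\nu(H)$ for its matching
number and $\chi'(H)$ for its chromatic index. For a real function $f$ we put
$f[S]=\sum_{s\in S}f(s)$. If $y$ is a nonnegative weighting of sets, the
{\em degree} $d_y(S)$ is the total weight of the sets containing $S$. A
{\em fractional matching} is a weighting of $E$ in which every vertex has degree
at most $1$.

Frankl and R\"odl \cite{FR} and Pippenger showed that regular hypergraphs with
small pair degrees have nearly perfect matchings, and Kahn \cite{Kahn} proved a
version for fractional matchings. Alon, Kim and Spencer \cite{AKS} obtained the
following bound, and asked whether it is tight.

\begin{theorem}\label{aks}
A $D$-regular linear $r$-graph on $n$ vertices has a matching missing
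$O(nD^{-1/(r-1)})$ vertices if $r>3$, and $O(nD^{-1/2}\log^{3/2}D)$ vertices if
$r=3$.
\end{theorem}

Extensions to larger pair degrees are given in \cite{KR,Vu,GK}. The exponent
$1/(r-1)$ marks the point at which a random set of uncovered vertices ceases to
span enough edges. For $r>3$, and $D$ not too small in terms of $n$, Kang,
K\"uhn, Methuku and Osthus \cite{KKMO} increased it by $\Theta(r^{-3})$; for
$r=4$ they obtain $11/32-o(1)$. Much more is known for Latin squares and other
dense pseudorandom $3$-graphs \cite{KPSY,Mont}. The exponent can never exceed
$1$:

\begin{example}\label{steiner}
Take disjoint copies of a Steiner system $S(2,r,v)$ with $r\nmid v$. This
$r$-graph is linear and regular of degree $D=(v-1)/(r-1)$. Every matching misses
a vertex in each copy, and so misses at least $n/(rD)$ vertices.
\end{example}

Our main result shows that for $r\le4$ this example gives the right exponent.
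Throughout the paper,
\[
\theta=\min\Big\{1,\frac2{r-2}\Big\}.
\]

\begin{theorem}\label{main}
For every $r\ge3$ and $\eps>0$ there is a $C$ with the following property. If an
$r$-graph $H$ has a fractional matching $x$ in which every pair of vertices has
degree at most $\alpha$, then
\[
\nu(H)\ge(1-C\alpha^{\theta-\eps})\,x[E].
\]
In particular, a $D$-regular linear $r$-graph on $n$ vertices has a matching
missing at most $CnD^{-\theta+\eps}$ vertices.
\end{theorem}

For designs the same error term holds for partitions into matchings.

\begin{theorem}\label{colour}
For every $r\ge3$ and $\eps>0$ there is a $C$ such that every linear $r$-graph
$H$ with $n$ vertices and maximum degree $\Delta\ge1$ satisfies
$\chi'(H)\le\Delta+Cn\Delta^{-\theta+\eps}$.
\end{theorem}

Thus the cells of a Latin square of order $n$ can be partitioned into
$n+n^{o(1)}$ partial transversals. For a pair of orthogonal Latin squares the
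same holds with common partial transversals. A Steiner triple system of order
$n$ has chromatic index at most $n/2+n^{o(1)}$. The error is conjectured to be
bounded, both for Latin squares \cite{CK,BGMM} and for Steiner triple systems
\cite{MNR}. The best earlier error term we know of is $n^{21/32+o(1)}$
\cite{KKMO}, which improved on \cite{MR}.

For $r=4$ one cannot take $\eps=0$ in Theorem~\ref{main}. The next example is
based on a Reed--Muller code; compare \cite{KM2}.

\begin{example}\label{code}
Delete the $k$ unit vectors from $\mathbb F_4^k$, and take as edges the affine
lines that remain. Put $D=(4^k-1)/3$ and let $B$ be the incidence matrix. Then
$BB^T/D$ differs from $I+J/D$, where $J$ is the all-ones matrix, by a matrix with
absolute row sums $O(k/D)$. So for large $k$ its inverse has bounded absolute
row sums. The weights $1/D$ give each vertex degree $1-O(k/D)$, and hence there
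is a perfect fractional matching $x(e)=(1+g[e])/D$ with $g=O(k/D)$. Here
$\alpha=O(1/n)$. But $\sum vv^T$ is zero over every line, and is the identity
matrix over $V$. So every matching misses at least $k\ge\log_4n$ vertices.
\end{example}

Improving a random matching by many short augmentations is an idea from
\cite{KKMO,KPSY}. The signed walks in the second half of our proof are related to
the chains of parity checks used in lower bounds for locally correctable codes
\cite{KM1,AG}, where the same exponent appears. Our couplings by entropy follow
the method of Marton \cite{Marton}. Some further problems are proposed in
Section~\ref{problems}.

\section{Proof of Theorem~\ref{main}}

\subsection{Reductions and notation}

Let $B$ be the vertex--edge incidence matrix, so that
$(Bz)(v)=\sum_{e\ni v}z(e)$. We identify multisets with integer vectors, and
write $\|\cdot\|$ for the $\ell^1$-norm. We assume that $\eps$ is small.
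Constants in $O(\cdot)$ depend only on $r$ and $\eps$. We shall prove the
following.

\begin{proposition}\label{core}
Let $r\ge4$ and let $\alpha$ be sufficiently small. Suppose that $r$ divides
$n=|V|$, and that $x$ is a fractional matching with pair degrees at most $\alpha$
and $\|\one-Bx\|\le\alpha n$. Then some matching misses at most
$\alpha^{\theta-3\eps}n$ vertices.
\end{proposition}

This implies the following for all $r\ge3$.
\begin{itemize}
\item[$(*)$] {\em If $x$ is a fractional matching on $n$ vertices with pair
degrees at most $\alpha$, then some matching has at least
$x[E]-O(\alpha^{\theta-3\eps}n)$ edges, and some matching misses
$O(\alpha^{\theta-3\eps}n)$ of the vertices with $(Bx)(v)=1$.}
\end{itemize}
For $r\ge4$, take $K$ disjoint copies of $H$, with $K$ large, and a set $W$ of
$\lceil(r-1)K\|\one-Bx\|\rceil$ new vertices. For each old vertex $v$, spread the
weight $1-(Bx)(v)$ evenly over new edges consisting of $v$ and $r-1$ vertices of
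$W$. Add fewer than $r$ isolated vertices for divisibility, and apply
Proposition~\ref{core}. At most $K\|\one-Bx\|+1$ new edges are used, and none of
them contains an old vertex with $(Bx)(v)=1$. Averaging over the copies gives
$(*)$. For $r=3$, take $K$ copies and $Kn$ new vertices, spread the weight of
each edge evenly over its extensions by one new vertex, and use the case $r=4$.

To deduce Theorem~\ref{main}, delete the vertices with $(Bx)(v)=0$ and put
$k_v=\lfloor1/(Bx)(v)\rfloor$. Take $K=\prod k_v$ copies of $H$, indexed by
$\prod_v\{1,\dots,k_v\}$. Identify copies of $v$ whose indices differ only in
coordinate $v$. Two of the resulting vertices lie in at most one common copy, so
the pair degrees are still at most $\alpha$. All vertex degrees lie in $(1/2,1]$,
so there are at most $2rKx[E]$ vertices. Now apply $(*)$, average over the
copies, and rename $\eps$.

From now on $r\ge4$, so $\theta=2/(r-2)$. Let
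$1/\delta=\lceil\alpha^{-\eta}\rceil$, and write
\[
a\lesssim b\quad\text{for}\quad a\le\delta^{-O(1)}b .
\]
None of the hidden exponents will depend on $\eta$. We take $\eta>0$ sufficiently
small in terms of them, and then $\alpha$ sufficiently small. Call a fractional
matching $x$ {\em admissible} if its pair degrees are $\lesssim\alpha$ and
$\|\one-Bx\|\lesssim\alpha n$.

The plan is as follows. In one step we remove a random collection $N$ of edges
and add another, so that the density $s$ of uncovered vertices drops to
$\sqrt\delta\,s$. Until $s$ is about $\alpha^{\theta/2}$, we can find $N$ in the
current matching. After that we choose $N$ in $H$ regardless of the matching, and
then choose the matching again so that it contains nearly all of $N$. The second
choice is possible for a single Poisson sample of edges, but $N$ is a union of
several dependent samples. We therefore divide $V$ into classes that can be
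rematched separately, one for each sample.

\subsection{Two lemmas}

A {\em Poisson sample} with intensity $y$ contains each object $a$ a Poisson
number of times, with mean $y(a)$, independently for different objects. We write
$\Pi_\lambda$ for a Poisson sample of vertices with intensity $\lambda$. The first
lemma compares the union of a Poisson sample of sets with a Poisson sample of
single vertices.

\begin{lemma}\label{coupling}
Let $y$ be a weighting of subsets of $\Omega\subseteq V$ of size at most
$\ell=O(1)$, and put $\rho(v)=d_y(\{v\})$. Suppose that $0<\sigma\le1$, that
$\rho\lesssim\sigma$, and that $d_y(S)\lesssim\alpha^\eps\sigma^{|S|}$ whenever
$|S|\ge2$. Let $Y$ be the sum of the sets in a Poisson sample with intensity $y$
and of an independent $\Pi_{2\sigma}$. Then for every
$\iota:\Omega\to\{1,-1\}$ there is a coupling of $Y$ with
$\Pi=\Pi_{\rho+2\sigma+\iota\sigma}$ such that
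\[
\Ex\sum_v\big(\iota(v)(Y(v)-\Pi(v))\big)_+=O(\alpha n).
\]
\end{lemma}

\begin{proof}
Write $D_vF(f)=F(f+\one_v)-F(f)$ and $D_S=\prod_{v\in S}D_v$. The cost in the
statement satisfies the triangle inequality. By Kantorovich duality
\cite[Chapter 5]{Villani}, its minimum over couplings is the supremum of
$\Ex F(Y)-\Ex F(\Pi)$ over functions $F$ with $0\le\iota(v)D_vF\le1$ for all $v$.

Fix such an $F$ and put $G(f)=\Ex F(f+X)$, where $X=\Pi_\sigma$. For
$0\le\tau\le1$, let $Y_\tau$ be the sum of a Poisson sample of sets with
intensity $\tau y$ and an independent $\Pi_{\sigma+(1-\tau)(\rho+\iota\sigma)}$.
We have to bound $\Ex G(Y_1)-\Ex G(Y_0)$. Since
$G(f+\one_a)-G(f)=\sum_{\emptyset\ne S\subseteq a}D_SG(f)$,
\[
\frac d{d\tau}\Ex G(Y_\tau)
=\Ex\Big(\sum_{|S|\ge2}d_y(S)D_SG(Y_\tau)
-\sigma\sum_v\iota(v)D_vG(Y_\tau)\Big).
\]
Put
\[
W_v=\sum_{S\ni v,\ |S|\ge2}\frac{d_y(S)}{|S|}
\prod_{u\in S-v}\frac{X(u)-\sigma}\sigma .
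\]
By the Poisson identity $\Ex D_u\phi(X)=\Ex\,\phi(X)(X(u)-\sigma)/\sigma$, the
derivative equals
\[
\sum_v\Ex\big[D_vF(Y_\tau+X)(W_v-\iota(v)\sigma)\big]
\le\sum_v\Ex(|W_v|-\sigma)_+\le\sum_v\Ex(W_v/\sigma)^{2k\ell},
\]
where we take $k=\lceil1/\eps\rceil$.

Expand the last power as a sum over sequences $T_1,\dots,T_{2k\ell}$ of sets of
the form $S-v$. A term vanishes unless every vertex that appears does so at least
twice. Otherwise the central moments of $X$ contribute
$O(\sigma^{|\bigcup T_i|})$. In such a term at least $2k$ of the sets meet an
earlier one: the other sets are disjoint, and each of them meets a later set,
which has fewer than $\ell$ elements.

Sum over the sets from last to first. There are $O(1)$ choices for the
intersection $T$ of $T_i$ with the earlier sets. For each choice, the sum over
$T_i$, including the factors $\sigma$ for its new vertices, is
$O(d_y(T+v)/\sigma^{|T|+1})$. This is $\lesssim1$, and it is
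$\lesssim\alpha^\eps$ if $T\ne\emptyset$. So the moment is
$\lesssim\alpha^{2k\eps}\le\alpha^2$.
\end{proof}

A random vector $\zeta\in\R^E$ is {\em noise of size $K$}, with respect to $x$, if
$\Ex\zeta=0$ and
\[
\Ex\langle\zeta,\phi\rangle^2\le K\sum_ex(e)\phi(e)^2
\qquad\text{for all }\phi\in\R^E .
\]
Put $X=\operatorname{diag}(x)$ and $A=BXB^T-I$. The off-diagonal entries of $A$
are the pair degrees, and its diagonal is $Bx-\one$. The second lemma will let us
correct the random fluctuations of each step in the following step.

\begin{lemma}\label{noise}
Let $x$ be admissible, let $\zeta$ be noise of size $K$, and let $\tau>0$. Then
$AB\zeta=B\xi+f$, where $|\xi|\le\tau x$ pointwise and
$\Ex\|f\|\lesssim K\alpha n/\tau$.
\end{lemma}

\begin{proof}
We may ignore edges of weight zero. Then the range of $B$ is that of $I+A$, and
is invariant under $A$. So $\xi_0=XB^T(I+A)^+AB\zeta$ satisfies $B\xi_0=AB\zeta$,
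where $^+$ denotes the pseudoinverse. Moreover
\[
\Ex\sum_e\frac{\xi_0(e)^2}{x(e)}
=\Ex\langle B\zeta,A(I+A)^+AB\zeta\rangle
\le K\operatorname{tr}A^2\lesssim K\alpha n .
\]
Let $\xi$ be the truncation of $\xi_0$ to $[-\tau x,\tau x]$. The lemma follows
from $|\xi_0(e)-\xi(e)|\le\xi_0(e)^2/(\tau x(e))$.
\end{proof}

We shall also use the Poincar\'e inequality \cite[Chapter 18]{LP}. If $F$ is a
function of a Poisson sample with intensity $y$, whose members may carry
independent coins, then $\operatorname{Var}F\le\sum_ay(a)\Ex(D_aF)^2$, where
$D_aF$ is the change caused by adding a copy of $a$.

\subsection{The improvement step}

Call a random vector $u\in\R^V$ {\em $(s,m)$-balanced} if
\[
u=c\one+B\zeta+f,
\]
where $c$ is a constant with $|c|\le s$, the vector $\zeta$ is noise of size
$\lesssim s$, and $\Ex\|f\|\le m$. A random set $U$ is $(s,m)$-balanced if
$\one_U$ is. In that case $\Ex|U|\le sn+m$.

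We treat two cases together.
\begin{description}
\item[Case I.] Here $\kappa=\theta/2$, and $U$ is the set of vertices missed by a
random matching $M$ with $\Prob(e\in M)\le2x(e)$ for all $e$. We extend $M$ to a
partition of $V$ into $r$-sets, called {\em cells}.
\item[Case II.] Here $\kappa=\theta$, and $U$ is any random set. The cells are the
single vertices.
\end{description}

\begin{lemma}\label{step}
There are $L\lesssim1$ and $C_0=O(1)$ for which the following holds. Let $x$ be
admissible and let $U$ be $(s,m)$-balanced, where
$\alpha^{\kappa-\eps}\le s\le\delta^{C_0}$. Give each cell independently one of
the {\em names} $1,\dots,L$, each with probability $\delta/L$, and otherwise no
name. Then one can choose a random multiset $N$ of edges, and a random matching
$Z$ inside $U\cup V(N)$, such that
\[
\one_U+BN-BZ\quad\text{is}\quad
\big(\sqrt\delta\,s,\ O(m)+\delta^{-O(1)}\alpha n\big)\text{-balanced}
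\]
and $\Ex Z(e)=O(s)x(e)$ for all $e$.

In Case I, $N$ is a set of named edges of $M$. In Case II, $N=N_1+\dots+N_L$, and
all vertices of the edges in $N_j$ are named $j$. Conditionally on $U$ and on a
random labelling that refines the names, each $N_j$ is a Poisson sample with
intensity $\lesssim sx$.
\end{lemma}

The new noise will be $O(\delta)\zeta+\zeta'$, where $\zeta'$ has size
$\lesssim s$ with an exponent that does not depend on the size of $\zeta$. So the
hidden exponents do not grow when the lemma is iterated.

\begin{proof}
Call a quantity {\em negligible} if its expected norm is
$O(m)+\delta^{-O(1)}\alpha n$. Let $U_0$ be the set of those $v\in U$ for which
$\Prob(v\in U)\le2s$. Since $\Prob(v\in U)=c+\Ex f(v)$, the set $U\setminus U_0$
is negligible. Apply Lemma~\ref{noise} with $\tau=s$, and note that
$A\one-(r-1)Bx$ is negligible. Then $w=(rs-(r-1)c)x-\xi$ satisfies
$0\le w\le2rsx$, and
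\begin{equation}\label{flat}
A\one_{U_0}+Bw-rs\one\quad\text{is negligible.}
\end{equation}
By choosing $w$ in this range to minimize the norm in (\ref{flat}), we make it a
function of $U$.

\medskip\noindent{\em Moves and rounds.}
Let $x^+$ give weight $x(e)/(r-1)!$ to every ordering of every edge $e$. In
Case~II put $x^-=x^+$. In Case~I fix a cyclic order on each cell, and let $x^-$
give weight $1$ to each of its $r$ rotations.

A {\em move} is a tree-like arrangement of ordered $r$-tuples, called its
{\em positive} and {\em negative edges}. The former are to be added and the
latter removed. Each {\em place} of a move is either shared by a positive and a
negative edge, or is {\em free}, that is, lies in just one edge. A {\em round} is
a weighting $y$ of moves. The {\em load} of a place at $v$ is the total weight of
the moves that have $v$ in that place. {\em Nominal} loads are computed as if
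$Bx=\one$ and the vector in (\ref{flat}) were zero.

The rounds form a forest. Its roots are $1/\delta$ {\em opening rounds}. Put
$\gamma=\delta(1-2\delta)$. A move in an opening round starts with an ordered
positive edge $e$. Either one of its places is designated as a {\em hole} and
holds a vertex of $U_0$, in which case the weight is $\gamma x(e)/r!$, or there
is no hole and the weight is $\gamma w(e)/r!$. Each place $h$ of $e$, counted when
it is not a hole, has nominal load $\gamma s$. At each such place we continue as
follows.
\begin{itemize}
\item In Case I attach a negative edge starting there, and multiply the weight by
its $x^-$-weight. For $2\le i\le r$, its $i$th place is an {\em output} of kind
$(h,i)$.
\item In Case II split the weight equally among $r$ alternatives. In one of them,
proceed as in Case I. In the others, indexed by $2\le i\le r$, attach nothing and
let the place $h$ itself be an output of kind $(h,i)$.
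\end{itemize}

A round has one child for each kind of output. The {\em level} $p$ of the child is
the nominal load of the outputs of this kind on negative edges. In Case II they
have the same nominal load on positive edges. The children of the roots form
generation $1$.

Fix an even integer $t\ge2/\eps$. The moves in generations $1,\dots,G$ are
{\em walks}: sequences of alternately positive and negative edges, each starting
at the last place of the previous one. In Case I a walk has positive edges
$e_0,\dots,e_t$, with $t$ negative edges between them. In Case II it has edges
$e_0,\dots,e_t$ in all, and both alternating signings are used. We fix a set of
free places, the {\em inputs}, all lying in $e_0,\dots,e_t$. We choose them so
that the first $k$ of these edges contain $\lfloor k/\kappa\rfloor+1$ inputs for
$1\le k\le t$, and the total number is
\[
\ell=\lfloor(t+1)/\kappa\rfloor+2 .
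\]
As $2/\kappa$ is an integer and $t$ is even,
\begin{equation}\label{pattern}
\text{any $k\le t$ consecutive edges $e_i$ contain at most $k/\kappa+1$ inputs.}
\end{equation}
The other free places are outputs, each of its own kind. Their number $\ell'$ is
$\ell-r$ in Case I and $\lceil(t+1)/\kappa\rceil$ in Case II, so $\ell'<\ell$. In
a round of level $p$, the weight of a walk is $p'=(1-4\delta)p/\ell$ times the
product of the $x^\pm$-weights of its edges. So the children have level $p'$.

Let $G$ be minimal with $(\ell'/\ell)^G\le\delta$. Rounds of generation $G+1$ have
no walks and no children. As $G=O(\log(1/\delta))$, the number of rounds is
$\lesssim1$ and all levels are $\gtrsim s$. If $\Lambda_i$ is the sum of the levels
in generation $i$, then
\begin{equation}\label{levels}
\Lambda_{i+1}=(1-4\delta)\frac{\ell'}\ell\Lambda_i,\qquad
\sum_i\Lambda_i=O(s),\qquad \Lambda_{G+1}=O(\delta s).
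\end{equation}

\medskip\noindent{\em Labels.}
Assign a separate name to each position that a negative edge can occupy in each
round. In Case II, rounds of generation $G+1$ receive names as if they had walks.
Let $L\lesssim1$ bound the number of names, and put $b=\delta/(rL)$. In Case I,
label the vertices of a cell named $j$ by $(j,1),\dots,(j,r)$ according to a
random rotation. In Case II give a vertex named $j$ one of these labels at random.
In both cases a vertex has a given label with probability $b$.

Every place of a move makes a demand on the label of its vertex.
\begin{itemize}
\item A hole demands that there be no label.
\item The $i$th place of a negative edge named $j$ demands $(j,i)$. In Case II
each of the $\ell$ inputs of a walk lies on a negative edge in one of the two
signings. This defines $\ell$ {\em input labels} for each round other than a root.
\item An input on a positive edge demands the label that the corresponding output
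of the parent round has when it lies on a negative edge.
\item An output on a positive edge, which occurs only in Case II, demands one of
the $\ell$ input labels of the corresponding child. The weight is split equally
among these alternatives.
\end{itemize}
Thus {\em each label is demanded on positive edges in at most one round}.

In Case II we add further moves to each round of level $p$. For each of its input
labels $(j,i)$, these {\em lone} moves consist of a single negative edge named
$j$, whose $i$th place is an input and which has no outputs. Their weights are
$\delta p\,x^-$, except in generation $G+1$, where they are $2p\,x^-$.

Summing over the edges of a move one at a time shows that, in each round,
\begin{equation}\label{two}
\text{the moves with given vertices in two given places have weight}
\lesssim\alpha ,
\end{equation}
unless we are in Case I and the two places lie in one negative edge. Delete all
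moves in which two places to which (\ref{two}) applies lie in one cell. Their
weight is $\lesssim\alpha n$. Also delete the opening moves whose positive edge
has, in a place other than a hole, a vertex where the load of that place exceeds
$2\gamma s$. By (\ref{flat}) these have negligible total weight.

Now the load of every place other than a hole is $O(s)$. The loads differ from the
nominal ones by a negligible amount in total. Here the old error $m$ is multiplied
only by $O(1)$, because it enters each of the $1/\delta$ opening rounds with a
factor $O(\gamma)$ and does not enter the other rounds.

Given the labels, put $y^*(a)=y(a)/\Prob(\text{the demands of $a$ are met})$ if
they are met, and $y^*(a)=0$ otherwise. Then $\Ex y^*=y$ and $y^*\lesssim y$, where
the probability and expectation refer to the labels only. Consider a place that
demands a given label. Let $q$ be its nominal load, and $\rho$ and $\rho^*$ its
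loads under $y$ and $y^*$. Given that $v$ has this label, $\rho^*(v)$ has mean
$\rho(v)/b$. Its variance is $\lesssim\alpha\rho(v)$ by (\ref{two}), since moves
that share no further cell contribute independently. Using
$(|z|-\tau)_+\le z^2/\tau$, we find for each $\tau\gtrsim q$ that
\begin{equation}\label{conc}
\sum_{v\text{ with this label}}\big(|\rho^*(v)-q/b|-\tau\big)_+
\quad\text{is negligible,}
\end{equation}
also after summation over all places and rounds. The same holds for the total load
of the holes of an opening round, on the unlabelled vertices of $U_0$, with
$\gamma/(1-\delta)$ in place of $q/b$.

\medskip\noindent{\em The inputs of a walk.}
Prescribe vertices for $j\ge2$ inputs. We claim that the walks in a round that
agree with this have weight
\begin{equation}\label{hidden}
\lesssim\alpha^\eps s^j .
\end{equation}
Divide the edges $e_i$ that contain prescribed inputs into maximal runs of
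consecutive indices. Consider a run of $k$ edges with $j'$ prescribed inputs, and
sum the product of its weights, starting from any one of its edges. That edge
contributes at most $1$, and $\lesssim\alpha$ if it has two prescribed inputs. Each
further $e_i$ has two known places and contributes $\lesssim\alpha$. The negative
edges of Case I contribute $1$.

So the sum is $\lesssim\alpha^{k-1}$ if $j'=k$, and $\lesssim\alpha^k$ otherwise.
By (\ref{pattern}) and $\kappa\le1$, it is $\lesssim\alpha^{\kappa(j'-1)}$ when
$k\le t$. A gap between two runs contains some $e_i$, and so contributes
$\lesssim\alpha$ once its ends are fixed. Hence the total weight is
$\lesssim s\alpha^{\kappa(j-1)}$, unless one run contains all the $e_i$. In that
case it is $\lesssim s\alpha^{\kappa(j-2)}$ and $j>t$. As
$s\ge\alpha^{\kappa-\eps}$, both bounds imply (\ref{hidden}).

\medskip\noindent{\em Sampling.}
Condition on $U$, the cells and the labels. For each round we take a Poisson sample
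of moves with intensity $y^*$. We now specify how these samples are coupled.

Divide the unlabelled vertices of $U_0$ uniformly at random into $1/\delta$ parts,
one for each opening round. Each part is distributed as the support of a Poisson
sample with intensity $-\log(1-\delta)\ge\delta$. The holes of the sampled moves
form a Poisson sample, and $\gamma/(1-\delta)\le\delta-\delta^2$. By (\ref{conc}) we
can couple each opening round with its part so that the number of moves with a hole
outside the part is negligible.

Next consider a round of level $p$ and its parent. A move has at most one output
of each kind. So the corresponding outputs in the parent's sample form a Poisson
sample of vertices, which we call the {\em feed}. Let $\Omega^+$ be the set of
vertices with the label demanded by inputs on positive edges. Let $\Omega^-$ be the
set of vertices with input labels, which is empty in Case I. We want a coupling in
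which, as multisets and up to a negligible error,
\begin{equation}\label{feed}
\text{inputs}\le\text{feed on }\Omega^+,\qquad
\text{feed}\le\text{inputs on }\Omega^- .
\end{equation}

Put $\sigma=\delta p/(\ell b)$. Let $\phi$, $\rho$ and $\lambda$ be the intensities
of the feed, the inputs of walks and the inputs of lone moves. In generations up to
$G$, (\ref{conc}) gives, up to negligible errors,
\begin{gather*}
\rho+3\sigma\le\frac pb-\sigma\le\phi\quad\text{on }\Omega^+,\\
\lambda\ge(\ell-1)\sigma,\qquad\rho\ge\frac p{\ell b}-5\sigma,\qquad
\phi\le\frac p{\ell b}+\sigma\quad\text{on }\Omega^- .
\end{gather*}
In particular $\rho+\lambda-\sigma\ge\phi$ on $\Omega^-$. By (\ref{hidden}),
Lemma~\ref{coupling} applies to the sets of inputs of walks, with $\iota=\pm1$ on
$\Omega^\pm$. On $\Omega^-$ we use part of the lone inputs as the summand
$\Pi_{2\sigma}$, and add the remaining lone inputs to both sides. Comparing the
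resulting Poisson sample with the feed vertex by vertex gives (\ref{feed}). In
generation $G+1$ the lone inputs suffice by themselves. Since the rounds form a
forest, all these couplings can be realized together.

\medskip\noindent{\em The edges removed and added.}
In Case II, let $N_j$ consist of all sampled negative edges named $j$. It has the
distribution stated in the lemma.

In Case I let $q_j$ be the nominal load of the first place of the negative edges
named $j$, and put $d_j=(1+\delta)q_j/b$. If a cell named $j$ is used as a negative
edge with total intensity less than $d_j$, make up the difference by independent
moves consisting of that cell alone. By (\ref{conc}) the total excess over the $d_j$
is negligible. Let $N$ be the set of edges of $M$ that occur as sampled negative
edges. We choose $C_0$ large, so that $d_j\le\delta$.

Two moves of a round {\em conflict} if their positive edges have a common vertex.
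Let $\omega(a)$ be the $y^*$-weight of the moves in conflict with $a$. We {\em keep}
a sampled move $a$ if it conflicts with no other sampled move and wins an independent
coin toss with probability $\min\{1,(1-3\delta)e^{\omega(a)}\}$. We always have
$\omega(a)\lesssim1$. As $C_0$ is large, $\omega(a)\le3\delta$ unless $a$ has a hole
where the load exceeds $2\delta$. Such moves have negligible weight. Every other
sampled move is kept with probability exactly $1-3\delta$.

Let $Z_0$ consist of the positive edges of the kept moves. To obtain $Z$, delete from
$Z_0$ each edge whose hole is outside the appropriate part, and each edge in which
some other vertex lies in no sampled negative edge. By our couplings $Z_0-Z$ is
negligible. Edges of $Z$ from the same round are disjoint by construction. Edges from
different rounds use different labels and different parts. So $Z$ is a matching. It
lies inside $U\cup V(N)$, since in Case I the cells outside $M$ are contained in $U$.

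\medskip\noindent{\em The new noise.}
Let $z_1$ be the expectation of $z=N-Z_0$ given $U$, the cells and the labels. Write
$a^+$ and $a^-$ for the vectors of positive and negative edges of a move $a$. Then
$z_1$ differs by a negligible vector from
\[
z_2=-(1-3\delta)\sum_ay^*(a)a^+
+\begin{cases}
\sum_j(1-e^{-d_j})\one_{\{e\in M:\ e\text{ is named }j\}}&\text{in Case I,}\\
\sum_ay^*(a)a^-&\text{in Case II,}
\end{cases}
\]
where $a$ ranges over the moves of all rounds. Let $z_3$ be the average of $z_2$ over
the labels. We claim that $\zeta'=(z-z_1)+(z_2-z_3)$ is noise of size $\lesssim s$.
By the triangle inequality in $L^2$ it suffices to treat one round.

Fix $\phi\in\R^E$. Let $\Phi(a)$ be the sum of $\phi(e)^2$ over the edges of $a$,
omitting in Case I the cells outside $M$. Adding $a$ to the sample affects only its
own edges and $O(1)$ kept moves in conflict with it. Thus the expected square of the
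change in $\langle z,\phi\rangle$ is
\[
O\Big(\Phi(a)+\sum_{a'\text{ in conflict with }a}y^*(a')\Phi(a')\Big).
\]
By the Poincar\'e inequality and $\omega\lesssim1$, the conditional variance of
$\langle z,\phi\rangle$ is
\begin{equation}\label{var}
\lesssim\sum_ay(a)\Phi(a)+s\sum_{e\in M}\phi(e)^2,
\end{equation}
with the last term present only in Case I. The variance of $\langle z_2,\phi\rangle$
over the labels also satisfies (\ref{var}). Indeed, moves with no common cell
contribute independently, and the moves meeting a given cell have weight $O(1)$.

Over all rounds, the moves that use an edge $e$ have total weight
\[
O\big(x(e)|e\cap U_0|+sx(e)+s\one_M(e)\big),
\]
and the expectation of this is $O(s)x(e)$. This proves the claim, and also the bound
on $\Ex Z(e)$.

\medskip\noindent{\em The new mean.}
We compute $Bz_3$ from the nominal loads, which makes a negligible error. By
(\ref{levels}), ignoring factors $1+O(\delta)$ changes the coefficient of $\one_U$ by
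$O(\delta)$ and that of $\one$ by $O(\delta s)$. With these conventions, the positive
edges of the opening rounds contribute $-\one_U-rs\one$.

In Case II the negative edges of the opening rounds contribute $rs\one$. The two
signings of the walks cancel, and the lone moves contribute $O(\delta s)\one$.

In Case I the name $j$ contributes $rq_j(\one-\one_U)$, and $\sum q_j=O(s)$. The
coefficient of $\one$ from the opening rounds is thus $r^2s-rs=\Lambda_1$. A walk has
one more positive edge than negative edges, so generation $i$ contributes
$-r\Lambda_i/\ell=\Lambda_{i+1}-\Lambda_i$. The sum telescopes to
$\Lambda_{G+1}=O(\delta s)$.

In both cases there are constants $c_1=O(\delta)$ and $c_2=O(\delta s)$, independent
of $x$, such that
\[
\one_U+BN-BZ=c_1\one_U+c_2\one+B\zeta'+(\text{a negligible vector}).
\]
Substituting $\one_U=c\one+B\zeta+f$ completes the proof.
\end{proof}

Since $s$ drops by a factor $\sqrt\delta$ each time, we shall apply Lemma~\ref{step}
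at most $O(1/\eta)$ times in all. The factors $O(1)$ multiplying $m$ therefore
accumulate to a factor $\lesssim1$.

\subsection{The first phase}

Let $x$ be as in Proposition~\ref{core}, let $L\ge2$ be as in Lemma~\ref{step}, and
put $s_1=\alpha^{\theta/2-\eps}$. We begin by moving nearly all the weight into $L$
classes.

\begin{lemma}\label{split}
Let $P=(P_1,\dots,P_L)$ be a uniformly random partition of $V$, and call an edge
{\em internal} if it lies in one class. With probability at least $1/2$ there is an
admissible $x'\lesssim x$ such that
\[
\sum_{e\text{ not internal}}x'(e)\lesssim\sqrt\alpha\,n,\qquad
\sum_{e\text{ internal}}(x(e)-x'(e))_+\lesssim\alpha n .
\]
\end{lemma}

\begin{proof}
Let $x^*=L^{r-1}x$ on internal edges and $x^*=0$ elsewhere. Two edges with at most
one common vertex are internal independently. So $x-x^*$ is noise of size
$\lesssim\alpha$. Put $g=B(x-x^*)$. Given the class of $v$, the variable $g(v)$ has
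mean zero, and changing the class of $u$ changes it by $\lesssim d_x(\{u,v\})$. By the
bounded differences inequality, $\Prob(|g(v)|>\tau)\le\alpha$ for a suitable $\tau$
with $\sqrt\alpha\le\tau\lesssim\sqrt\alpha$.

Now $g=B(XB^Tg)-Ag$. Truncate $g$ to $[-\tau,\tau]$ in the first term, and apply
Lemma~\ref{noise} to the second. With $\tau'=(r+1)\tau$ we obtain $g=B\xi+f$, where
$|\xi|\le\tau'x$ and $\Ex\|f\|\lesssim\alpha n$. Put
\[
x''=(1-\tau')(x^*+\xi)+\tau'x .
\]
Then $x''\ge x$ on internal edges, $0\le x''\le2\tau'x$ on the others, and
$\|Bx''-Bx\|\le\|f\|$. Decreasing the weights by at most $\|f\|$ in total gives a
fractional matching $x'$. The lemma follows from Markov's inequality.
\end{proof}

From now on $P$ is conditioned on the event in Lemma~\ref{split}. In the rest of this
subsection we work with $x'$, conditionally on $P$.

Put $\delta_0=\delta^{C_0+1}$, taking $C_0$ to be an integer, and
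$q=\delta_0(1-3\delta_0)$. Divide $V$ uniformly at random into $1/\delta_0$ parts. Each
part is the support of a Poisson sample with intensity at least $\delta_0$. Apply
Lemma~\ref{coupling} with $\sigma=\delta_0^2$ and $\iota=1$. It couples each part with a
Poisson sample of edges of intensity $qx'$, so that in expectation $O(\alpha n)$ of these
edges are not contained in the part.

Keep a sampled edge if it meets no other edge of its sample and wins a coin toss. Choose
the coins so that each sampled edge is kept with probability exactly $1-r\delta_0$. The
kept edges that lie in their parts form a matching. The vector of all kept edges has mean
$(1-3\delta_0)(1-r\delta_0)x'$. By the Poincar\'e inequality, as in (\ref{var}), it
differs from its mean by noise of size $\lesssim1$. So the uncovered set is
$((r+3)\delta_0,m)$-balanced with $m\lesssim\alpha n$.

Apply Case I of Lemma~\ref{step} repeatedly, each time removing $N$ and adding $Z$, until
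$s<s_1$. The probability that $e$ is in the matching starts at no more than $x'(e)$ and
grows by $O(s)x'(e)$ in each step, so it stays at most $2x'(e)$. Call the final matching
$M$. Its uncovered set is $(s,m)$-balanced with $s<s_1$ and $m\lesssim\alpha n$. The
constant $c$ does not depend on $P$, and $x'\lesssim x$. Hence this set is also
$(s,m)$-balanced with respect to $x$, without the conditioning on $P$.

The next lemma says that $M$ can be made to contain nearly all of a sparse random set of
edges, even after some information about $M$ has been fixed. We write $\Ent$ for Shannon
entropy.

\begin{lemma}\label{remove}
Let $\Gamma$ be a discrete random variable on the same probability space as $M$, and let
$p\lesssim s_1$. On an extension of this space there is a Poisson sample $N$ with
intensity $px'$, independent of $\Gamma$, such that
\[
\Ex\|(N-\one_M)_+\|\lesssim p\Ent(\Gamma)+p^2n+\alpha n .
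\]
\end{lemma}

\begin{proof}
Let $R$ be the first of the samples with intensity $qx'$. For every edge we may toss in
advance the coins that decide, in each step, whether it gets a name if it is a cell. Let
$R^\circ$ be the set of kept edges of $R$ for which these coins never give a name. Then
$\Ex|R^\circ\setminus M|=O(\alpha n)$. Given $R$, its isolated edges belong to $R^\circ$
independently, each with probability at least $1/2$.

Mark each member of $R$ independently with probability $\tau\le1/2$, to be chosen below.
Let $R_1$ and $R_2$ be the marked and unmarked parts. We first show that there is a
$c=c(r)>0$ such that, given $R_1$, every fixed set $S$ of edges avoiding $V(R_1)$
satisfies
\begin{equation}\label{rich}
\Ex\exp(-|R^\circ\cap S|)\le\exp(-cq\,x'[S]).
\end{equation}
Let the members of $R_2$ in $S$ arrive at uniform times in $[0,1]$, and the other members
at uniform times in $[1,2]$. Let $K$ be the number of arrivals in $S$. Let $K'$ be the
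number of arrivals that meet an earlier arrival in $S$. These occur at rate at most $rqK$,
so the exponential martingale gives $\Ex\exp((r+1)K'-CqK)\le1$ with $C=2re^{r+1}$. At least
$K-(r+1)K'$ members of $S$ are isolated in $R$. Since $(1+e^{-1})/2<e^{-1/3}$, H\"older's
inequality bounds the left side of (\ref{rich}) by
\[
\Ex e^{-(K-(r+1)K')/3}\le\big(\Ex e^{-(1-Cq)K/2}\big)^{2/3}.
\]
As $K$ is Poisson with mean at least $qx'[S]/2$, this proves (\ref{rich}).

Take $\tau=2p/(cq)$. Let $I_e$ indicate that $e$ is a marked member of $R^\circ$. Order the
edges, and let $S$ be the random set of edges $e$ with
\[
\Prob(I_e=1\mid\Gamma,\ (I_{e'})_{e'<e})<px'(e).
\]
Go through the edges in order. We can generate indicators $I'_e$ that equal $1$ with
conditional probability exactly $1-e^{-px'(e)}$, given $\Gamma$ and all earlier indicators,
and that satisfy $I'_e\le I_e$ for $e\notin S$. They form the support of a Poisson sample
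$N$ independent of $\Gamma$, and
\[
\Ex\|(N-\one_{R^\circ})_+\|\le p\,\Ex x'[S]+p^2n .
\]
It remains to show that $\Ex x'[S]\lesssim\Ent(\Gamma)+pn$.

The mark of $e$ is independent of the event $e\in R^\circ\cap S$. So
$\tau\Ex|R^\circ\cap S|\le p\,\Ex x'[S]$, that is,
\begin{equation}\label{poor}
\Ex|R^\circ\cap S|\le\tfrac12cq\,\Ex x'[S].
\end{equation}
Let $S'$ consist of the edges of $S$ that avoid $V(R_1)$, so that $x'[S]\le x'[S']+r|R_1|$.
Given $R_1$, the set $S'$ is determined by $\Gamma$ and one bit for each member of $R_1$.

We use the following consequence of Jensen's inequality: if random variables $\Psi_i$
satisfy $\Ex e^{\Psi_i}\le1$ for each fixed $i$, then $\Ex\Psi_J\le\Ent(J)$ for every random
index $J$. Applied to (\ref{rich}), conditionally on $R_1$, it gives
\[
cq\,\Ex x'[S']-\Ex|R^\circ\cap S'|\le\Ent(\Gamma)+\Ex|R_1| .
\]
Since $\Ex|R_1|=O(pn)$ and $q\gtrsim1$, this and (\ref{poor}) yield the required bound.
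\end{proof}

\subsection{The second phase}

We now complete the proof of Proposition~\ref{core}. Let $M_j$ be the set of edges of $M$
inside $P_j$. We shall modify the $M_j$, together with random sets
$U\subseteq Q\subseteq V$, preserving the following properties.
\begin{enumerate}[(i)]
\item For each $j$, the pair $(P,M_j)$ has its original distribution.
\item For each $j$, the set $P_j\setminus Q$ is a union of edges of $M_j$. Moreover
$Q\setminus U$ is the vertex set of a matching.
\item $\Ex|Q|\lesssim s_1n$.
\item $U$ is $(s,m)$-balanced with respect to $x$, where $s<s_1$ and $m\lesssim s_1^2n$.
\end{enumerate}
Nothing is required of the joint distribution of $M_1,\dots,M_L$. By (ii), some matching
misses exactly $U$. Initially $U$ is the set missed by $M$, and $Q$ is the set missed by
$\bigcup M_j$. Then (iii) follows from Lemma~\ref{split} and $\Prob(e\in M\mid P)\le2x'(e)$.

Suppose that $s\ge\alpha^{\theta-\eps}$, and put $\Gamma=(U,Q)$. By (iii) and the
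subadditivity of entropy, $\Ent(\Gamma)\lesssim s_1n$.

First we choose names that are independent of $\Gamma$ but mostly agree with the classes.
Order the vertices. Let $\mu_v$ be the distribution of the class of $v$ given $\Gamma$ and
the classes of the earlier vertices. By the chain rule, the relative entropies of the
$\mu_v$ with respect to the uniform distribution have expected sum at most
$\Ent(\Gamma)+\log2$. Call $v$ {\em exceptional} if $\mu_v(j)<1/(2L)$ for some $j$. By
Pinsker's inequality, the expected number of exceptional vertices is $\lesssim s_1n$.

If $v$ is not exceptional and lies in $P_j$, name it $j$ with probability
$\delta/(L\mu_v(j))$, and otherwise leave it unnamed. If $v$ is exceptional, give it each
name with probability $\delta/L$, regardless of its class. The names are then independent
of each other and of $\Gamma$, and have the distribution required in Lemma~\ref{step}.

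Apply Case II of that lemma, using fresh randomness for all further choices. We obtain $Z$
and $N_1,\dots,N_L$. Given $P$, $\Gamma$ and the labels, each $N_j$ is a Poisson sample with
intensity at most $px$, for some constant $p\lesssim s$. An edge of $N_j$ lies in
$P_j\setminus Q$ unless it meets $Q$ or contains an exceptional vertex. The expected number
of such edges is $\lesssim ps_1n$.

By thinning $N_j$ and adding independent edges, we obtain a sample $\tilde N_j$ that is
Poisson with intensity $px'$ given $P$, $\Gamma$ and the labels. By Lemma~\ref{split}, the
expected number of internal edges lost in the thinning is $\lesssim\alpha n$.

Fix $j$. By (i), we can extend $(P,\Gamma,M_j)$ by a run of the first phase that produces
$M_j$. Apply Lemma~\ref{remove} to this run, conditionally on $P$. It gives a joint
distribution of $(P,\Gamma,M_j,\tilde N_j)$ in which both $(P,\Gamma,M_j)$ and
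$(P,\Gamma,\tilde N_j)$ have their present distributions. In it, the expected number of
edges of $\tilde N_j$ inside $P_j$ that are repeated or are not in $M_j$ is
\[
\lesssim p\Ent(\Gamma)+p^2n+\alpha n\lesssim s_1^2n .
\]
Discard $M_j$ and draw it again from this joint distribution, conditionally on the actual
values of $P$, $\Gamma$ and $\tilde N_j$. Do this separately for each $j$. The distribution
of $(P,\Gamma,M_j)$ is unchanged, so (i) and (ii) still hold.

Let $N'$ be the set of edges that avoid $Q$ and belong to both $N_j$ and $M_j$ for some $j$.
We have shown that $\Ex\|N-N'\|\lesssim s_1^2n$. Let $Z'$ be the set of edges of $Z$ inside
$U\cup V(N')$. Since $Z$ is a matching inside $U\cup V(N)$, we have
$\|Z-Z'\|\le r\|N-N'\|$. Put
\[
Q'=Q\cup V(N'),\qquad U'=(U\cup V(N'))\setminus V(Z').
\]
These sets satisfy (ii), and $\Ex|Q'\setminus Q|\lesssim sn$. Moreover
$\one_{U'}=\one_U+BN'-BZ'$. By Lemma~\ref{step}, the set $U'$ is
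$(\sqrt\delta\,s,\ O(m)+\delta^{-O(1)}s_1^2n)$-balanced.

After $O(1/\eta)$ repetitions we have $s<\alpha^{\theta-\eps}$, and (i)--(iv) hold
throughout. At that point
\[
\Ex|U|\le sn+m\lesssim\alpha^{\theta-2\eps}n .
\]
So in some outcome $|U|\le\alpha^{\theta-3\eps}n$. This proves Proposition~\ref{core}, and
with it Theorem~\ref{main}.\qed

\section{Proof of Theorem~\ref{colour}}

We first colour most of the edges, and then spread out the uncoloured ones.

\begin{proof}
For $d=\Delta,\Delta-1,\dots,1$, suppose that the remaining hypergraph has maximum degree at
most $d$. Apply $(*)$ with $x=1/d$, and with $\eps/3$ in place of $\eps$. This gives a
matching that misses $O(nd^{-\theta+\eps})$ of the vertices of degree $d$. Give it colour $d$
and remove it. Also set aside one edge at each vertex that still has degree $d$. We end with
a proper colouring in $\Delta$ colours of all but $m=O(n\Delta^{1-\theta+\eps})$ edges.

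We now colour these $m$ edges one at a time. For each of them we uncolour at most $r^2$ other
edges, which go on a pile. Put $T=\lfloor r^5m/\Delta\rfloor+1$, and let $X$ be the current set
of vertices that lie in at least $T$ edges of the pile. At all times $|X|\le r^3m/T$.

Let $e$ be the next edge. For each $v\in e$ choose a colour $c_v$ that is missing at $v$. Let
$X_v$ consist of $X$ and the vertices of all edges of colour $c_v$ that meet $X$, so that
$|X_v|\le r|X|$. Forbid a colour if, for some $v\in e$, an edge of that colour contains $v$ and
meets $X_v-v$. By linearity at most $r^2|X|<\Delta$ colours are forbidden. Give $e$ a colour $c$
that is not.

For each $v\in e$ that lies in another edge $f_v$ of colour $c$, recolour $f_v$ with $c_v$, and
put on the pile the other edges of colour $c_v$ that meet $f_v$. The edges $f_v$ are distinct by
linearity, and so they are disjoint. Hence the colouring is again proper. By the choice of $c$,
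the new edges on the pile avoid $X$.

In the end the pile has maximum degree at most $T+r^2$. It can be coloured greedily with
$r(T+r^2)=O(n\Delta^{-\theta+\eps})$ further colours.
\end{proof}

\section{Open problems}\label{problems}

For $r\ge5$ there is still a gap between Theorem~\ref{main} and Example~\ref{steiner}.

\begin{problem}
Does Theorem~\ref{main} hold with $\theta=1$ for every $r$?
\end{problem}

Example~\ref{code} obtains an obstruction to matchings from a code with many short parity checks.
This suggests that a positive answer would require new bounds for locally correctable codes. For
$r=4$ we know no construction better than that example.

\begin{problem}
For $r=4$, can $C\alpha^{1-\eps}$ in Theorem~\ref{main} be replaced by $C\alpha\log(2/\alpha)$?
\end{problem}

Theorem~\ref{colour} is strongest when $\Delta$ is close to $n$. The first part of its proof works
equally well for every $n$: for $r\le4$ it leaves uncoloured a hypergraph of average degree
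$\Delta^{o(1)}$. We expect that the maximum degree can be made as small.

\begin{conjecture}
Every linear $3$-graph or $4$-graph of maximum degree $\Delta$ has chromatic index at most
$\Delta+\Delta^{o(1)}$.
\end{conjecture}

\begin{thebibliography}{99}
\small

\bibitem{AGS} R.~Aharoni, A.~Georgakopoulos and P.~Spr\"ussel, Perfect matchings in $r$-partite
$r$-graphs, {\em European J. Combin.} 30 (2009).

\bibitem{AKS} N.~Alon, J.~H.~Kim and J.~Spencer, Nearly perfect matchings in regular simple
hypergraphs, {\em Israel J. Math.} 100 (1997).

\bibitem{AG} O.~Alrabiah and V.~Guruswami, Near-tight bounds for 3-query locally correctable binary
linear codes via rainbow cycles, FOCS 2024.

\bibitem{BGMM} N.~Besharati, L.~Goddyn, E.~S.~Mahmoodian and M.~Mortezaeefar, On the chromatic number
of Latin square graphs, {\em Discrete Math.} 339 (2016).

\bibitem{CK} N.~Cavenagh and J.~Kuhl, On the chromatic index of Latin squares, {\em Contrib. Discrete
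Math.} 10 (2015).

\bibitem{FR} P.~Frankl and V.~R\"odl, Near perfect coverings in graphs and hypergraphs, {\em European
J. Combin.} 6 (1985).

\bibitem{GK} S.~Gould and T.~Kelly, Advancing the R\"odl nibble: new bounds on matchings and the list
chromatic index of hypergraphs, arXiv:2511.11375.

\bibitem{Kahn} J.~Kahn, A linear programming perspective on the Frankl--R\"odl--Pippenger theorem,
{\em Random Structures Algorithms} 8 (1996).

\bibitem{KKMO} D.~Y.~Kang, D.~K\"uhn, A.~Methuku and D.~Osthus, New bounds on the size of nearly perfect
matchings in almost regular hypergraphs, {\em J. London Math. Soc.} 108 (2023).

\bibitem{KPSY} P.~Keevash, A.~Pokrovskiy, B.~Sudakov and L.~Yepremyan, New bounds for Ryser's conjecture
and related problems, {\em Trans. Amer. Math. Soc. Ser. B} 9 (2022).

\bibitem{KR} A.~Kostochka and V.~R\"odl, Partial Steiner systems and matchings in hypergraphs, {\em Random
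Structures Algorithms} 13 (1998).

\bibitem{KM1} P.~Kothari and P.~Manohar, An exponential lower bound for linear 3-query locally correctable
codes, STOC 2024.

\bibitem{KM2} P.~Kothari and P.~Manohar, Exponential lower bounds for smooth 3-LCCs and sharp bounds for
designs, FOCS 2024.

\bibitem{LP} G.~Last and M.~Penrose, {\em Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{Marton} K.~Marton, A simple proof of the blowing-up lemma, {\em IEEE Trans. Inform. Theory} 32
(1986).

\bibitem{MNR} M.~Meszka, R.~Nedela and A.~Rosa, Circulants and the chromatic index of Steiner triple systems,
{\em Math. Slovaca} 56 (2006).

\bibitem{MR} M.~Molloy and B.~Reed, Near-optimal list colorings, {\em Random Structures Algorithms} 17 (2000).

\bibitem{Mont} R.~Montgomery, A proof of the Ryser--Brualdi--Stein conjecture for large even $n$,
arXiv:2310.19779.

\bibitem{PS} A.~Pokrovskiy and B.~Sudakov, A counterexample to Stein's equi-$n$-square conjecture, {\em Proc.
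Amer. Math. Soc.} 147 (2019).

\bibitem{Villani} C.~Villani, {\em Optimal Transport: Old and New}, Springer, 2009.

\bibitem{Vu} V.~H.~Vu, New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help,
{\em Random Structures Algorithms} 17 (2000).

\end{thebibliography}

\end{document}
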